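\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Fundamental Groups of Tangent Cones at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated group is the fundamental group of a tangent cone at infinity of a complete manifold of nonnegative Ricci curvature if and only if it is virtually nilpotent. Every such group arises from a complete metric of positive Ricci curvature on a Euclidean space. The same classification holds for tangent cones of Ricci limit spaces. We also realize the half cylinder over any closed manifold of positive Ricci curvature as a tangent cone at infinity, and show that the nullhomotopy radius of a contractible manifold of positive Ricci curvature need not have a linear bound. In the opposite direction, on every open manifold of nonnegative Ricci curvature almost every tangent cone at infinity is simply connected.
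\end{abstract}

\section{Introduction}

A lower bound on curvature restricts the topology of an open manifold. It also restricts the topology of the spaces that one sees when looking at the manifold from far away, and these spaces are our subject.

\begin{dfn}
A \emph{tangent cone at infinity} of a complete manifold $(M,d)$ is a pointed Gromov-Hausdorff limit of $(M,d/r_i,p)$, where $p$ is fixed and $r_i\to\infty$.
\end{dfn}

Under nonnegative sectional curvature the tangent cone at infinity is a metric cone, and hence contractible. Cheeger and Colding \cite{ChCo} showed that every tangent cone at infinity is still a metric cone under nonnegative Ricci curvature and Euclidean volume growth. Without a volume assumption these spaces need not be polar \cite{Men} and need not have integer Hausdorff dimension \cite{PaWe}.

For the manifold itself, the finitely generated fundamental groups are known. They are virtually nilpotent by work of Milnor \cite{Mil} and Gromov \cite{Gr}, and Wei \cite{Wei} and Wilking \cite{Wilk} realized all finitely generated virtually nilpotent groups. Milnor's conjecture that $\pi_1(M)$ is always finitely generated was disproved by Bru\`e, Naber and Semola \cite{BNS}; see Wu and Yan \cite{WuYa} for dimensions four and five.

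Much less was known for tangent cones at infinity. They have universal covers by Sormani and Wei \cite{SoWe}, and are semi-locally simply connected by Wang \cite{Wa}. Building on work of Sormani \cite{Sor}, Wylie \cite[Corollary 1.6]{Wy} proved that they are their own universal covers when $M$ has small linear diameter growth. On the other hand, some of the examples in \cite{BNS}, whose fundamental group is $\mathbb{Q}/\mathbb{Z}$, have $\R^3\times S^1$ as a tangent cone at infinity. Our main result determines which finitely generated groups occur, and shows that no topology in $M$ is needed to produce them.

\begin{thm}\label{Main}
For a finitely generated group $\Gamma$ the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is virtually nilpotent.
\item $\Gamma$ is the fundamental group of a tangent cone at infinity of a complete manifold of nonnegative Ricci curvature.
\item $\Gamma$ is the fundamental group of a tangent cone at infinity of a complete metric of positive Ricci curvature on some $\R^N$.
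\item $\Gamma$ is the fundamental group of a tangent cone at a point of a Ricci limit space.
\end{enumerate}
The cones in (3) and (4) can be taken to be smooth Riemannian manifolds.
\end{thm}

Here a Ricci limit space is a pointed limit of complete manifolds of fixed dimension with a uniform lower Ricci bound. The dimension $N$ depends on $\Gamma$, and we make no attempt to minimize it. The same method prescribes the geometry of a tangent cone.

\begin{thm}\label{Cyl}
Let $Z$ be a closed connected Riemannian manifold with $\Ric>0$, or more generally with $\Ric+\Hess\,\varphi>0$ for some function $\varphi$. Then $Z\times[0,\infty)$ is a tangent cone at infinity of a complete metric of positive Ricci curvature on some $\R^N$. It is also a tangent cone at a point of a Ricci limit space.
\end{thm}

The closest earlier results prescribe metric cones, which are contractible; see Colding and Naber \cite{CoNa} and Li and Zhou \cite{LiZh}.

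To describe what happens inside the manifold, recall the following notions from \cite{Wy}.

\begin{dfn}
For $r<R$, the \emph{geometric semi-local fundamental group} $G(p,r,R)$ is the image of $\pi_1(\overline{B_p(r)},p)$ in $\pi_1(B_p(R),p)$. The \emph{nullhomotopy radius} $\rho(r)$ is the infimum of those $R$ for which the natural map $G(p,r,R)\to\pi_1(M)$ is injective.
\end{dfn}

Wylie proved that $G(p,r,(1+\varepsilon)r)\cong\pi_1(M)$ for large $r$ if $M$ is asymptotically polar, and remarked that he knew no manifold of nonnegative Ricci curvature where this fails. It must fail when $\pi_1(M)$ is infinitely generated. We find that it can fail on $\R^N$, with any constant in place of $1+\varepsilon$.

\begin{cor}\label{Null}
For every finitely generated virtually nilpotent group $\Gamma$ there are a complete metric of positive Ricci curvature on some $\R^N$ and sequences $r_i,k_i\to\infty$ such that $G(p,r_i,k_ir_i)$ surjects onto $\Gamma$. If $\Gamma$ is nontrivial, then $\limsup_{r\to\infty}\rho(r)/r=\infty$.
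\end{cor}

These cones are nevertheless exceptional. The tangent cones at infinity of $M$ form a compact space on which $\R$ acts by rescaling. The next theorem is what remains of Wylie's corollary when the growth hypothesis is dropped.

\begin{thm}\label{Typical}
Let $M$ be a complete open manifold of nonnegative Ricci curvature. With respect to any rescaling invariant Borel probability measure, almost every tangent cone at infinity of $M$ is simply connected. In particular, $M$ has a simply connected tangent cone at infinity.
\end{thm}

The difficulty in Theorem \ref{Main} is that a collapsed nilmanifold has to appear at infinitely many scales of one manifold. After each appearance it must be filled in, in a dimension that does not depend on how far it has collapsed. We start from a shrinking nilmanifold, as in \cite{Wei,Wilk}, and remove one central torus at a time. The torus becomes contractible inside a compact Lie group, and the resulting bundle of Lie groups is then untwisted. The ideas of inserting each stage at a point of the next, and of untwisting between stages, come from \cite{BNS}, where the untwisting is done differently. Our necks combine the horns of \cite{ChCo} with the slowly varying cross sections of \cite{CoNa}; compare also \cite{HNW,LiZh}.

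The next section collects facts about weighted manifolds. Sections 3, 4 and 5 prove the three main tools: the Neck Lemma, the Filling Lemma and the Untwisting Lemma. They are combined in Section 6 to give Theorems \ref{Main} and \ref{Cyl}. The last section contains the proofs of Corollary \ref{Null} and Theorem \ref{Typical}.

\section{Weighted manifolds}

Most of our constructions take place on weighted manifolds, and the weight is traded for a small sphere at the end. In this section we fix the conventions and the curvature formulas. We write $g_S$ for the unit round metric on a sphere.

\begin{dfn}
For a function $f$ on $(M,g)$ put $\Ric_f=\Ric+\Hess f$, $\Ric_f^q=\Ric_f-df^2/q$ and $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$. We call $(M,g,f)$ \emph{$q$-positive} if $\Ric^q_f>0$.

A \emph{piece} is a compact connected weighted manifold with one outer boundary component and at most one inner one, with $f$ constant on each. On both, $\nu$ is the unit normal pointing from the inner side to the outer side, $\II$ is the second fundamental form $\frac12L_\nu g$, and $\cH=\mathrm{tr}\,\II-\nu f$. The outer boundary is \emph{convex} if $\II\geq0$ and $\cH>0$.
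\end{dfn}

The property of being $q$-positive is preserved by increasing $q$, rescaling $g$, or adding a constant to $f$. We will use the following theorem of Perelman \cite{Per}, in the weighted form due to Reiser and Tripaldi \cite[Section 3]{ReTr}.

\begin{lemma}\label{Glue}
Suppose that the outer boundary of one $q$-positive piece is identified with the inner boundary of a second by an isometry matching the weights. If $\II_1\geq\II_2$ and $\cH_1\geq\cH_2$, then the union has a smooth $q$-positive weighted metric which agrees with the given ones outside an arbitrarily small neighborhood of the seam. If both weights vanish, the new weight may be taken to vanish.
\end{lemma}

If $f=0$, $\Ric>0$ and $\II\geq0$ on the outer boundary, we can arrange $\II>0$ without changing the boundary metric. Indeed, multiply $g$ by $e^{2\varepsilon u}$ for small $\varepsilon$, where $u$ is supported near the boundary and $u=0$, $\nu u>0$ on it. The next lemma is also standard \cite{Wr}.

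\begin{lemma}\label{Local}
Let $(g_0,f_0)$ and $(g_1,f_1)$ be $q$-positive near a closed submanifold and have the same $1$-jets along it. Then $(g_0,f_0)$ can be changed in an arbitrarily small neighborhood, by a $C^0$-small amount, so that it remains $q$-positive and equals $(g_1,f_1)$ near the submanifold. Common symmetries are preserved.
\end{lemma}
\begin{proof}
Let $d$ be the distance to the submanifold. Interpolate linearly with a cutoff $\chi(d)$ of small support such that $|d\chi'|,|d^2\chi''|\leq\varepsilon$. The two pairs differ by $O(d^2)$, and $\Ric_f^q$ is affine in the second derivatives. So the new tensor is a convex combination of the two old ones up to $O(\varepsilon+d)$.
\end{proof}

Next we consider fibers. Let $F$ be a closed manifold given as an iterated bundle with connections, the structure groups acting isometrically on the successive fibers. Let $\gamma_i$ be the corresponding orthogonal blocks of the metric, of ranks $d_i$, and put $\gamma_\sigma=\sum e^{2\sigma_i}\gamma_i$.

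\begin{lemma}\label{Fibers}
Let $(Q,g,f)$ be a weighted manifold and let the $\sigma_i$ be functions on $Q$.
\begin{enumerate}
\item[(a)] On $Q\times F$ with metric $g+\gamma_\sigma$ and weight $\hat f=f+\sum d_i\sigma_i$,
\[
\Ric_{\hat f}=\Big(\Ric_f-\sum d_i\,d\sigma_i^2\Big)\oplus\Big(\Ric(\gamma_\sigma)-\sum(\Delta_f\sigma_i)\,e^{2\sigma_i}\gamma_i\Big).
\]
Over a boundary of $Q$, $\cH$ is unchanged and $\II$ acquires the eigenvalue $\nu\sigma_i$ on the $i$th block.
\item[(b)] Suppose that a single fiber $(F,e^{2\sigma}\gamma)$ is twisted over $Q$ by a connection with curvature $\Omega$ and compact structure group of isometries. Suppose that the Killing fields of unit vectors in its Lie algebra have length at most $\varepsilon$ in the metric $e^{2\sigma}\gamma$. Then the formula for $\Ric_{\hat f}$ holds up to an error of norm at most
\[
C\big(\varepsilon^2|\Omega|^2+\varepsilon|\nabla\Omega|+\varepsilon|\Omega|(|df|+|d\sigma|)\big),
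\]
where $C$ depends only on the dimensions.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the diagonal blocks come from the same pointwise computation as for a multiply warped product. For $X\in TQ$ the mixed term is $\mathrm{div}\,S-d\,\mathrm{tr}\,S$, computed in $F$, where $S=\sum(X\sigma_i)\pi_i$ and $\pi_i$ projects onto the $i$th block. The trace is constant on $F$. Each $\pi_i$ is a difference of vertical projections of Riemannian submersions with minimal fibers, and such a projection is divergence free. So the mixed term vanishes.

For constant $\sigma$, O'Neill's formulas \cite[9.36]{Be} give errors that are quadratic in the tensor $A$ or linear in its divergence, and $A$ is half the Killing field of $\Omega$ up to sign. In general the metric is $e^{2\sigma}(e^{-2\sigma}g+\gamma)$. The conformal changes and $\Hess\hat f$ add only errors of the form $A*d\sigma$ and $A*df$. This proves (b).
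\end{proof}

Taking $F=S^q$ and $\sigma=-f/q$, so that $\hat f=0$, we find that for an integer $q\geq2$
\begin{equation}\label{Unweight}
\Ric\big(g+e^{-2f/q}g_S\big)>0\quad\text{if}\quad\Ric_f^q>0\ \text{ and }\ e^{-2f/q}|\Delta_ff|<q(q-1).
\end{equation}

\begin{ex}\label{Cone}
Let $(\Sigma^n,h)$ be closed with $\Ric>0$. Consider $dr^2+a(r)^2h$ with $f=-\beta\log r$. Dots will always denote derivatives in $t=\log r$. With $p=\dot a/a$ the mixed terms vanish and
\begin{align}
r^2\Ric_f^q(\partial_r,\partial_r)&=\beta-\beta^2/q+np(1-p)-n\dot p,\label{Rad}\\
\Ric_f^q|_{T\Sigma}&=\Ric(h)-(a/r)^2\big(\dot p+p(np+\beta-1)\big)h.\label{Tan}
\end{align}
On a level set of $r$ we have $\II=p/r$ and $\cH=(np+\beta)/r$.

When $a=\kappa r$ we speak of a \emph{weighted cone}. It is invariant under scaling. For small $\kappa$ it satisfies $\Ric_f^{2\beta}\geq cr^{-2}$ for some $c>0$, with radial value $\beta/(2r^2)$. For a function $\tau(t)$ on it, $r^2\Delta_f\tau=\ddot\tau+(n-1+\beta)\dot\tau$.
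\end{ex}

\section{The Neck Lemma}

In this section we show how to continue a piece beyond a convex boundary. The point is that $q$ depends only on the final metric. It does not depend on the initial metric or on the path that joins them.

\begin{lemma}[Neck Lemma]\label{Neck}
Let $h_0,h_1$ be metrics on a closed manifold $\Sigma^n$ that are joined by a path of metrics with $\Ric>0$, and let $\eta,\lambda>0$. There is a $q$-positive piece $\Sigma\times[0,1]$ whose inner boundary is $c^2h_0$ for some $0<c\leq1$, with $\II=0$ and $0<c\cH\leq\eta$, and whose outer boundary is $h_1$. We may require either of the following.
\begin{enumerate}
\item[(a)] On the outer boundary $\II\geq\lambda$ and $\cH\geq n\lambda$, and $q=1$. This assumes that $\Ric(h_1)>(n-1)\lambda^2h_1$.
\item[(b)] On the outer boundary $\II\geq0$ and $\cH\geq\lambda$, and $q$ depends only on $h_1$ and $\lambda$.
\end{enumerate}
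If $h_0=h_1$ is round, the piece is rotationally symmetric.
\end{lemma}
\begin{proof}
Choose $\beta,\kappa>0$ and $0<\gamma<1$ with $n\gamma(1+\gamma)<\beta/4$ and
\begin{equation}\label{Room}
\Ric(h_1)>\kappa^2(1+\gamma)\big(n(1+\gamma)+\beta-1\big)h_1,
\end{equation}
and let $q\geq2\beta$. For (a) take $\kappa=\lambda$ and $\beta,\gamma$ small. For (b) take $\beta$ large and $\kappa=c_1/\sqrt\beta$, with $c_1$ depending only on $h_1$. Put $f=-\beta\log r$ and start at $r=r_0\geq\beta/\eta$.

First use the metric $dr^2+h_{s(t)}$, where $s$ runs from $0$ to $1$, is constant near both ends, and satisfies $|\dot s|,|\ddot s|\leq\delta$. The radial part of $\Ric_f^q$ is at least $(\beta/2-C\delta)/r^2$. The tangential part is $\Ric(h_s)+O(r^{-2})$, and the mixed part is $O(\delta/r)$. So this metric is $q$-positive if $\delta$ is small and $r_0$ is large.

Continue with $dr^2+a^2h_1$, where initially $a=1$, and let $p$ increase from $0$ to $1+\gamma$ with $0\leq\dot p\leq\beta/(8n)$. Then (\ref{Rad}) is at least $\beta/8$. This takes an interval in $t$ whose length is independent of $r_0$. So for large $r_0$ the ratio $a/r$ stays small and (\ref{Tan}) is positive.

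Finally keep $p=1+\gamma$. Now $a/r$ increases without bound, and we stop when it equals $\kappa$. Until then (\ref{Tan}) is positive by (\ref{Room}). Rescale so that the outer boundary is $h_1$. There $\II=(1+\gamma)\kappa$ and $\cH=(n(1+\gamma)+\beta)\kappa$, which gives (a) or (b). On the inner boundary $c\cH=\beta/r_0\leq\eta$.
\end{proof}

For small $\eta$, Lemma \ref{Glue} allows a rescaled copy of this neck to be attached to any given convex outer boundary with metric $h_0$.

\begin{cor}\label{Puncture}
Let $V$ be $q$-positive of dimension $m\geq3$, with $q\geq1$, and let $x$ be an interior point with $df(x)=0$. After a $C^0$-small change in an arbitrarily small neighborhood of $x$, the ball $B_x(3\delta)$ has curvature $1$ and constant weight for all small $\delta$. For any $\eta>0$, the ball $B_x(\delta)$ can then be replaced by a rotationally symmetric neck, preserving $q$-positivity. The new inner boundary is a round sphere of radius $c\leq\delta$ with $\II=0$ and $0<c\cH\leq\eta$.
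\end{cor}
\begin{proof}
Apply Lemma \ref{Local} in normal coordinates. Then use Lemma \ref{Neck}(a) with $h_0=h_1=\sin^2\delta\,g_S$ and $\lambda=\cot\delta$.
\end{proof}

We call this operation \emph{puncturing} $V$ at $x$.

\section{The Filling Lemma}

In this section we enlarge a piece of the form $E\times D^k$ to a disc. Let $(E,g_E)$ be a closed connected manifold with $\Ric>0$.

\begin{dfn}
A piece is \emph{$E$-admissible} if its outer boundary is $E\times S^{k-1}$, is convex, and has a metric that is joined to $g_E+g_S$ through metrics with $\Ric>0$.
\end{dfn}

\begin{lemma}[Filling Lemma]\label{Fill}
Let $E$ be stably parallelizable. For each sufficiently large $k$ there is a number $q_0=q_0(g_E,k)$ with the following property. Let $m=\dim E+k$ and $q\geq q_0$. Any $q$-positive $E$-admissible piece can be extended, by attaching the complement of a tube $E\times D^k$ in the interior of $D^m$, to a $q$-positive piece whose outer boundary is a convex round sphere.

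If $E$ is a round sphere of dimension at least two, this holds for all $k\geq3$ with $q_0=1$.
\end{lemma}
\begin{proof}
We first put a metric with $\Ric>0$ on $D^m$ which contains $E$ in a standard way. For large $l$, embed $E$ with trivial normal bundle in an open hemisphere of $S^l$. Choose a metric $g_0$ on $S^l$ which is the product of $g_E$ and a flat metric near $E$, and is round outside a compact subset of that hemisphere.

Move linearly from $g_0$ to the round metric along a family $g_s$, $0\leq s\leq\pi/2$. Since $\int_0^{\pi/2}\tan s\,ds=\infty$, we can choose the parameter so that $g_s=g_0$ near $s=0$, so that $g_s$ is round for $s\geq s_1$, where $s_1<\pi/2$, and so that $A=\frac12g_s^{-1}\partial_sg_s$ has operator norm at most $\frac12\tan s$. On the join $S^l*S^j=S^{l+j+1}$ consider
\[
ds^2+\cos^2s\,g_s+\sin^2s\,g_{S^j}.
\]
For $s\leq s_1$, its Ricci tensor in the directions of $s$ and $S^l$ is the sum of a bounded tensor independent of $j$ and of
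\[
-j\,\Hess(\sin s)/\sin s=j\big(1\oplus(1-\cot s\,A)\big)\geq j/2.
\]
In the directions of $S^j$ it equals $j+l-\cot s\,\mathrm{tr}A>0$. So $\Ric>0$ for all large $j$.

The metric is round outside a compact subset of an open hemisphere. Hence a slightly smaller spherical cap is a disc $D^m$ with convex round boundary that contains $E$. Along $E$ the metric has the same $1$-jet as the product of $g_E$ with a $k$-ball of curvature $1$. By Lemma \ref{Local} we may assume that it is this product near $E$.

Puncture the $k$-ball at its center and take the product with $E$. We obtain a $1$-positive metric on $D^m$ minus a tube. Its inner boundary has metric $h_1=g_E+c^2g_S$, with $\II=0$ and $\cH$ equal to a constant $\lambda$. All of this depends only on $g_E$ and $k$. Lemma \ref{Neck}(b) joins any $E$-admissible boundary to a rescaled copy of it, with $q_0$ depending only on $h_1$ and $\lambda$.

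Now let $E=S^e$. On $S^{k-1}*S^e$ use the metric
\[
ds^2+\cos^2s\,g_{S^{k-1}}+b(s)^2g_{S^e},\qquad b(s)=\varepsilon b_1(s/\varepsilon),
\]
where $b_1$ is concave, equals $s$ near $0$, and equals $1$ on $[2,\infty)$, and $\varepsilon<\pi/8$. Its Ricci eigenvalues are
\begin{gather*}
k-1-e\,\frac{b''}b,\qquad k-1+e\tan s\,\frac{b'}b,\\
-\frac{b''}b+(e-1)\frac{1-b'^2}{b^2}+(k-1)\tan s\,\frac{b'}b,
\end{gather*}
and all of them are positive. Restricting to a hemisphere of $S^{k-1}$ gives a disc with totally geodesic boundary $S^{k-2}*S^e$. The same formulas show that replacing $b$ by $(1-u)b+u\sin s$, $0\leq u\leq1$, joins the boundary metric to the round one through metrics with $\Ric>0$. Make the boundary strictly convex, and attach a neck from Lemma \ref{Neck}(a) to make it round.

The region $s\geq\pi/4$ of the disc is the product of the sphere $S^e$ of radius $\varepsilon$ with a region of curvature $1$ that does not depend on $\varepsilon$. Puncture this second factor at an interior point with $\eta=1$, obtaining a radius $c$, and then fix $\varepsilon\leq c$. After scaling by $1/c$, the inner boundary has metric $h_1=g_{S^{k-1}}+(\varepsilon/c)^2g_{S^e}$, with $\Ric(h_1)\geq h_1$, $\II=0$ and $\cH\leq1$. So we can finish with Lemma \ref{Neck}(a), taking $\lambda=1/n$ and $n=k+e-1$.
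\end{proof}

\section{The Untwisting Lemma}

In this section $\Gamma$ is a finitely generated virtually nilpotent group. We construct a manifold with fundamental group $\Gamma$ whose compact subsets all fit into admissible pieces of one fixed type. We begin with the topology.

\begin{lemma}\label{Tower}
There are a finite subgroup $\Phi$ of $K=SU(l)$ and a tower of closed $\Phi$-manifolds $P_0\to P_1\to\dots\to P_c=K$, with $\Phi$ acting on $K$ by left translation and $\pi_1(P_0/\Phi)\cong\Gamma$, such that the following holds for $j<c$.

There are a special unitary group $G_j$, a homomorphism $\iota_j:K\to G_j$, and a closed connected proper subgroup $H_j\subset G_j$ normalized by $\iota_j(\Phi)$. Let $\Phi$ act on $G_j$ by conjugation. Then $P_j\to P_{j+1}$ is a $\Phi$-equivariant principal $H_j$-bundle, and there is a $\Phi$-equivariant map $u_j:P_j\to G_j$ with $u_j(ph)=u_j(p)h$ for $h\in H_j$.
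\end{lemma}
\begin{proof}
Let $\Lambda\subset\Gamma$ be a torsion-free nilpotent normal subgroup of finite index, $\Phi=\Gamma/\Lambda$, and $\mathcal N$ the Malcev completion of $\Lambda$. The induced extension of $\Phi$ by $\mathcal N$ splits, because $\Phi$ is finite and $\mathcal N$ is nilpotent and uniquely divisible. So $\Gamma$ acts on $\mathcal N$ by affine maps extending the left action of $\Lambda$; compare \cite{Wilk}.

Let $1=Z_0\subset\dots\subset Z_c=\mathcal N$ be the upper central series and $Y_j=\Lambda\backslash\mathcal N/Z_j$. Then $Y_j\to Y_{j+1}$ is a $\Phi$-equivariant principal bundle for a torus $T_j$ on which $\Phi$ acts by automorphisms. Embed $\Phi$ in $K$, with $l\geq2$. The manifold $(Y_0\times K)/\Phi=(\mathcal N\times K)/\Gamma$ has fundamental group $\Gamma$.

Fix $j$. Take a faithful unitary representation $V$ of $T_j\rtimes\Phi$ on which $T_j$ has determinant one. The $\Phi$-vector bundle $Y_j\times_{T_j}V$ embeds equivariantly and isometrically in $Y_{j+1}\times U$ for some unitary representation $U$ of $\Phi$ \cite[Section 2]{Seg}. Thus each $y\in Y_j$ gives a linear isometric embedding $e(y):V\to U$, with
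\[
e(yt)=e(y)t,\qquad e(\phi y)=\phi\,e(y)\phi^{-1}.
\]
Enlarge $U$ so that it contains $V$ as a $\Phi$-subrepresentation of codimension at least two and is the restriction of a representation of $K$. This is possible because every representation of $\Phi$ occurs in such a restriction. Put $G_j=SU(U)$, $H_j=T_j\times SU(V^\perp)$, and
\[
R_j=\{(y,g)\in Y_j\times G_j:\ g|_V=e(y)\}.
\]
This is a principal $H_j$-bundle over $Y_{j+1}$ and a principal $SU(V^\perp)$-bundle over $Y_j$. The group $\Phi$ acts on it diagonally.

Working downward from $P_c=K$, let $P_j$ be the pullback of $R_j$ along $P_{j+1}\to Y_{j+1}$, and let $u_j$ be the coordinate $g$. Then $P_0\to Y_0\times K$ is an equivariant iterated bundle with connected, simply connected fibers. Hence $\pi_1(P_0/\Phi)\cong\Gamma$.
\end{proof}

Put $E=(K\times G_0\times\dots\times G_{c-1})/\Phi$. A product of bi-invariant metrics induces a metric $g_E$ with $\Ric>0$. The substitution $g_j\mapsto\iota_j(s)^{-1}g_j\iota_j(s)$, where $s$ is the coordinate in $K$, identifies $E$ with $(\Phi\backslash K)\times\prod G_j$. So $E$ is parallelizable.

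\begin{lemma}[Untwisting Lemma]\label{Untwist}
For each $k\geq3$ there are a number $q$, a complete $q$-positive manifold $X$ with $\pi_1(X)\cong\Gamma$, a point $x\in X$ with $df(x)=0$, and $q$-positive $E$-admissible pieces $V_L\cong E\times D^k$, such that each compact subset of $X$ embeds isometrically, with its weight, in the interior of $V_L$ for all large $L$.
\end{lemma}
\begin{proof}
All objects below are $\Phi$-invariant. The group $\Phi$ acts freely on the total spaces, since they map to $K$, and all seams are smoothed in the quotient. Constants are independent of $L$.

\emph{The fibers and the cones.}
Choose invariant connection forms $\theta_j$ on $P_j\to P_{j+1}$ and put $a_j=20^{c-j}$. Define metrics on $P_j$ by
\[
\gamma_c(\tau)=e^{-2\tau}g_K,\qquad\gamma_j(\tau)=\gamma_{j+1}(\tau)+e^{-2a_j\tau}|\theta_j|^2.
\]
Let $F_j(\tau)$ be $P_j\times G_0\times\dots\times G_{j-1}$ with the metric $\gamma_j(\tau)+\sum_{i<j}e^{-2a_i\tau}g_{G_i}$. Put
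\[
C_0=2(\dim E)^2(a_0+1)^2,\qquad\beta=4C_0,\qquad q=2\beta+1.
\]

Let $\mathfrak m_j$ be the orthogonal complement of the Lie algebra $\mathfrak h_j$ in that of $G_j$. Define representations of $\Phi$ by $\R^{k_c}=\R^k$, with the trivial action, and $\R^{k_j}=\mathfrak m_j\oplus\R^{k_{j+1}}$. Let $\mathcal C_j$ be the weighted cone over the unit sphere of $\R^{k_j}$, and let $D_j$ be the $k_j$-dimensional ball of radius $\pi/4$ and curvature $1$, with $f=0$. Fix $\kappa$ so small that Example \ref{Cone} applies and that each $D_j$ can be glued, by Lemma \ref{Glue}, to the part of $\mathcal C_j$ where $\kappa r\geq\sin(\pi/4)$.

\emph{The estimates.}
We will place $F_j(\tau)$ over a base $Q$ that carries a function $\tau$, using the weight $\hat f$ of Lemma \ref{Fibers}. During the construction of $V_L$, the base is either a fixed piece rescaled by a factor comparable to $e^\tau$, or a segment of a cone on which $r$ is comparable to $e^\tau$.

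Suppose that a fiber whose structure group has Killing fields of length $O(e^{-a_j\tau})$ is twisted over $P_{j+1}$, or over $Q\times P_{j+1}$. Suppose also that the connection is bounded in $C^2$ in fixed charts, with $t$ as the coordinate along a cone. Write $a=a_{j+1}$. In these charts the metric is bounded below by a multiple of $e^{-2a\tau}$ and has first derivatives $O(e^{2\tau})$. So its Christoffel symbols are $O(e^{4a\tau})$, and $|\Omega|+|\nabla\Omega|=O(e^{7a\tau})$. Since $a_j=20a$,
\begin{equation}\label{Error}
\text{the error in Lemma \ref{Fibers}(b) is }O(e^{-3\tau}).
\end{equation}
The product factors $G_i$, $i<j$, are always added afterwards by Lemma \ref{Fibers}(a). By induction on the tower, $\Ric(F_j(\tau))\geq-Ce^{-3\tau}$.

Suppose now that for some constant $c_1>0$
\begin{equation}\label{Carry}
\Ric_f^{2\beta}-C_0\,d\tau^2\geq c_1e^{-2\tau}\quad\text{and}\quad\Delta_f\tau\geq c_1e^{-2\tau}.
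\end{equation}
We have $d\hat f^2/q\leq df^2/(2\beta)+d(\hat f-f)^2$, and by the choice of $C_0$,
\[
\sum d_i\,d\sigma_i^2+d(\hat f-f)^2\leq C_0\,d\tau^2.
\]
So Lemma \ref{Fibers} shows that the total space, even when twisted as in (\ref{Error}), is $q$-positive once $\tau$ is large. Across a seam, the fiber directions satisfy the hypothesis of Lemma \ref{Glue} if $\tau$ is continuous, is constant on the seam, and $\nu\tau$ does not decrease.

We need two ways to get (\ref{Carry}). On a cone it holds if $\tau=\tau(t)$ satisfies $p_0\leq\dot\tau\leq1$ and $\ddot\tau\geq-\dot\tau$ for some $p_0>0$. On a $2\beta$-positive piece, solve $\Delta_fu=1$ with $u=0$ on the inner boundary and $u$ equal to a large constant on the outer one. By Hopf's lemma $\nu u>0$ on the whole boundary. Then $\tau=\mathrm{const}+\varepsilon u$ satisfies (\ref{Carry}) for all small $\varepsilon$. The function $u$ is invariant by uniqueness.

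\emph{The space $X$.}
Glue $D_0$ to the end of $\mathcal C_0$. Put $\tau=\tau_*+\log r$ on the cone and $\tau=\mathrm{const}+\varepsilon u$ on $D_0$, with $\varepsilon$ small. Place $F_0(\tau)=P_0$ over this base. For large $\tau_*$, which we now fix, the result is $q$-positive. Its quotient by $\Phi$, with the seam smoothed, is $X$. It is a vector bundle over $P_0/\Phi$, so $\pi_1(X)\cong\Gamma$. Any point $x$ over the center of $D_0$ is a critical point of the weight.

Cut $X$ off at $r=L$. Say that we are in \emph{state $j$} if the space built so far is $(F_j\times D^{k_j})/\Phi$, and ends with $F_j(\tau)$ over a segment of $\mathcal C_j$ on which $\dot\tau=1$, $r$ is comparable to $e^\tau$, and $r$ is at least a fixed multiple of $L$. We are now in state $0$. For large $L$ we pass from state $j$ to state $j+1$ in three steps. Write $G=G_j$ and $H=H_j$.

\emph{Step 1: making $H$ a subgroup of $G$.}
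The normal homogeneous metric on $H\backslash G$ has $\Ric>0$, since $G$ is semisimple. The point $(H,0)$ of $(H\backslash G)\times D_{j+1}$ is fixed by $\Phi$ and has tangent space $\R^{k_j}$. Puncture at this point, with $\eta$ small enough that the result can be attached to $\mathcal C_j$. Do not yet smooth the seam between the neck $Q'$ and the remaining piece $Q''$. Rescale, so that we have a chain
\[
\mathcal C_j,\quad Q',\quad Q'',\quad\mathcal C_{j+1}.
\]

On the last cone take $\dot\tau=1$. Choose $\varepsilon$ on $Q''$, and then a much smaller $\varepsilon$ on $Q'$, so that $\nu\tau$ increases across the last two seams. Prolong the first cone by an interval in $t$ on which $\dot\tau$ decreases to a constant $p_0$, so small that $\nu\tau$ increases across the first seam too. These choices are independent of $L$, so $\tau-\log r$ changes by a bounded amount.

Over the first cone and over $Q'$ place $F_j(\tau)$. Over $Q''$ we twist it as follows. Let $\hat Q\subset G\times D_{j+1}$ be the principal $H$-bundle over $Q''$. The section $\exp\mathfrak m_j$ trivializes it equivariantly over the ball that was removed and over a neighborhood of that ball. Let $\mu=dg\,g^{-1}$. Choose an invariant connection $\omega$ on $\hat Q$ which is trivial near the inner boundary and equals $\mu_{\mathfrak h}$ near the outer boundary.

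Let $H$ act on $P_j\times\hat Q$ by $(p,z)h=(ph,h^{-1}z)$. On the quotient use the metric
\[
g_{Q''}+\gamma_{j+1}(\tau)+e^{-2a_j\tau}|\theta_j+\omega|^2,
\]
and add the factors $G_i$, $i<j$. This is a connection metric over $Q''\times P_{j+1}$ with fiber $H$ and structure group $H\times H$. By (\ref{Error}) and (\ref{Carry}) it is $q$-positive. Near the inner boundary it is the untwisted metric with fiber $F_j(\tau)$. Near the outer boundary the connection has no curvature in the normal direction, so $\II$ has the block form of Lemma \ref{Fibers}(a).

In the space built so far, $P_j\times D^{k_j}$ has now been enlarged to $(P_j\times_HG)\times D^{k_{j+1}}$.

\emph{Step 2: shrinking $H\backslash G$.}
Over $\mathcal C_{j+1}$ place the fiber $P_j\times_HG$ with the metric
\[
\gamma_{j+1}(\tau)+e^{-2a_j\tau}\big(e^{2\psi}|\mu_{\mathfrak m}|^2+|\theta_j+\mu_{\mathfrak h}|^2\big),
\]
together with the factors $G_i$, $i<j$. The initial value of $\psi(t)$ is determined by Step 1 and is large and positive. Let $\psi$ decrease to $0$ and then stay there, with $-1\leq\dot\psi\leq0$ and $0\leq\ddot\psi\leq1$. In the directions of $\mathfrak m_j$, the form $\II$ changes from zero to a negative value across the seam, so Lemma \ref{Glue} applies.

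This fiber is also a bundle over $P_{j+1}$ with fiber $G$ and structure group $H$. Since $\psi\geq0$, the metric on $G$ is obtained from a bi-invariant one by shrinking along a subgroup, so it has nonnegative sectional curvature \cite{Ch}. The Killing fields of $H$ have length $e^{-a_j\tau}$, whatever the value of $\psi$. By (\ref{Error}), the Ricci curvature of the whole fiber is at least $-Ce^{-3\tau}$.

The logarithmic scale $\sigma=\psi-a_j\tau$ of the new block satisfies $|\dot\sigma|\leq a_0+1$ and
\[
-r^2\Delta_f\sigma\geq-1+(k_{j+1}-2+\beta)a_j>0.
\]
So Lemma \ref{Fibers}(a) gives $q$-positivity as before. The length of this step depends on $L$, but $r$ remains comparable to $e^\tau$ throughout.

\emph{Step 3: untwisting.}
Once $\psi=0$ the metric on $G$ is bi-invariant, and we may regard all of $G$ as the structure group. The map $[p,g]\mapsto u_j(p)g$ trivializes $P_j\times_HG$ over $P_{j+1}$, equivariantly for $\Phi$. In this trivialization the connection is a fixed invariant $1$-form $\alpha$ on $P_{j+1}$. Replace it by $\chi(t)\alpha$, where $\chi$ falls from $1$ to $0$ on an interval of length one. By (\ref{Error}) and (\ref{Carry}) the metric stays $q$-positive. Where $\chi=0$ the fiber is $F_{j+1}(\tau)$, and we are in state $j+1$.

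\emph{The end.}
In state $c$ the fiber is $K\times\prod G_j$, and its Ricci curvature is bounded below by a positive multiple of $e^{2\tau}$. We may therefore let $\dot\tau$ fall from $1$ to $0$ on an interval of length one, since this costs only $O(r^{-2})$ in the fiber directions. The resulting piece $V_L$ is diffeomorphic to $E\times D^k$ and has convex boundary. The boundary metric comes from a product of bi-invariant metrics and a round sphere. Rescaling the factors joins it to $g_E+g_S$, so $V_L$ is $E$-admissible.
\end{proof}

\section{Discs and tangent cones}

In this section we prove Theorems \ref{Main} and \ref{Cyl}. Both will follow from the next lemma.

\begin{lemma}\label{Nest}
Let $m\geq3$ and $q\geq2$ be integers. Let $W_i\cong D^m$ be $q$-positive pieces with convex round boundary, and let $x_i\in W_i$ satisfy $df(x_i)=0$ and $d(x_i,\partial W_i)\to\infty$. Suppose that $(W_i,x_i)$ converges to $(X,x)$. Then $(X,x)$ is a tangent cone at infinity of a complete metric of positive Ricci curvature on $\R^{m+2q}$. It is also a tangent cone at a point of a Ricci limit space.
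\end{lemma}
\begin{proof}
We build compact unweighted manifolds $M_0\subset M_1\subset\cdots$ with $\Ric>0$. Each is homeomorphic to $D^m\times S^q\times S^q$, and its boundary is a product of three round spheres with $\II>0$. Each step changes the previous manifold only near its boundary. For $M_0$ take the product of a spherical cap and two spheres, and make the boundary strictly convex.

Given $M_{i-1}$, call its two $q$-spheres $S$ and $S'$. The sphere $S$ will carry the weight while $S'$ is filled in. Write the boundary as the product of $(\Sigma,h)=S^{m-1}\times S'$ with $S$, and let $b$ be the radius of $S$.

Take the weighted cone over $(\Sigma,h)$ with $\beta=1$, starting at $r=1/\kappa$. Place $S$ over it with radius $e^{-f/q}=b(\kappa r)^{1/q}$. For small $\kappa$ the result has $\Ric>0$ by (\ref{Unweight}), and $\II\leq\kappa$ on its inner boundary. So it can be glued to $M_{i-1}$.

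Next form a $q$-positive piece $A_i$ by gluing rescaled copies of the following.
\begin{enumerate}
\item A short segment of the cone.
\item The product of $S'$ with $W_i$ punctured at $x_i$, with radius $\delta_i\leq1/i$ and small $\eta$. The radius of $S'$ is chosen to make the inner boundary a multiple of $h$. It is at most a multiple of $\delta_i$ determined by $h$, so we may assume that it is less than $1/i$. We also take the change of metric near $x_i$ to tend to zero.
\item The extension given by the last statement of Lemma \ref{Fill}, with $E=S'$ and $k=m$. Its outer boundary is a round $S^{m+q-1}$.
\item The product of a new round sphere $S''$ of dimension $q$ with an $m$-dimensional spherical cap, punctured at an interior point.
\end{enumerate}
Since the cone is scale invariant, a rescaled copy of $A_i$ continues it smoothly at any radius $r$. Let $\lambda_i$ be the total factor by which $W_i$ is then scaled. It is proportional to $r$, while the radius of $S$ over $A_i$ is proportional to $r^{1/q}$. Choose $r$ so large that (\ref{Unweight}) holds on $A_i$, that the radius of $S$ there is less than $\lambda_i/i$, that $\lambda_i\geq i$, and that the cone has length at least one.

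Place $S$ over $A_i$ and make the outer boundary strictly convex. This is $M_i$. In the next step $S''$ carries the weight and $S$ is filled in.

The union $M$ is complete and has $\Ric>0$. Its homeomorphism type changes during the $i$th step through
\[
D^m\times S'\times S\ \subset\ D^{m+q}\times S\ \subset\ D^m\times S''\times S.
\]
Thus $M_{i-1}\to M_i$ factors up to homotopy through the factor $S$, and $M_{i-1}\to M_{i+1}$ is nullhomotopic. So $M$ is contractible. The regions between successive boundaries are simply connected, because they are complements of tubes of codimension at least three in simply connected manifolds. Hence $M$ is simply connected at infinity. By Stallings' theorem \cite{St}, a contractible open manifold of dimension at least five with this property is diffeomorphic to Euclidean space.

Fix $p\in M_0$ and rescale $M$ by $1/\lambda_i$. The hypersurface $\partial B_{x_i}(2\delta_i)\times S'\times S$ has mean curvature $(m-1)\cot2\delta_i$, and its diameter tends to zero. Since $\Ric>0$, mean curvature comparison shows that the compact region it encloses lies within distance $O(\delta_i)$ of it. This region contains $p$. Outside it, out to a distance that tends to infinity, $M$ is a warped product over $W_i$ with fibers whose diameters tend to zero. So $(M,d/\lambda_i,p)$ converges to $(X,x)$.

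For the last assertion, nest the discs in the opposite order. Puncture $W_i$ at $x_i$ with $\delta_i\to0$, and with $\eta$ so small that a rescaled copy of $W_{i+1}$ can be glued into the hole. Stop at $W_n$, and double along $\partial W_1$ using Lemma \ref{Glue}. Placing a sufficiently small $S^q$ over the double gives closed manifolds of dimension $m+q$ with $\Ric>0$, by (\ref{Unweight}). Let $n\to\infty$, with the fibers shrinking to points, and pass to a convergent subsequence. By the same mean curvature comparison, the nested regions shrink to a point of the limit, and $X$ is a tangent cone at that point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Assume (1). Construct $E$ as in Section 5, and fix $k$ large enough for the Filling Lemma. The Untwisting Lemma gives $X$ and the pieces $V_L$. The Filling Lemma extends them to discs which are $q$-positive for one integer $q$ independent of $L$. These discs converge to $X$ as $L\to\infty$. Lemma \ref{Nest} now gives (3) and (4), with the smooth manifold $X$ as the cone. Clearly (3) implies (2).

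Conversely, let $Y$ be a cone as in (2) or (4). It is a limit of $n$-manifolds whose lower Ricci bounds tend to zero, so with a limit measure it is an $\mathrm{RCD}(0,n)$ space. Its universal cover is simply connected by \cite{Wa}, and is again an $\mathrm{RCD}(0,n)$ space by Mondino and Wei \cite{MoWe}. The Bishop-Gromov inequality and Milnor's argument \cite{Mil} show that finitely generated subgroups of $\pi_1(Y)$ have polynomial growth. They are virtually nilpotent by \cite{Gr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cyl}]
By compactness, $(Z,\varphi)$ is $e$-positive for all large $e$. Embed $Z$ in a Euclidean space with codimension $e+1$, and let $E$ be the normal sphere bundle. As a hypersurface of Euclidean space, $E$ is stably parallelizable. Fix a connection, and let $g_\varepsilon$ be the connection metric with fibers of radius $\varepsilon\exp(-\varphi/e)$. By Lemma \ref{Fibers}(b) there is $\varepsilon_0$ such that $\Ric(g_\varepsilon)>0$ for all $\varepsilon\leq\varepsilon_0$. Put $g_E=g_{\varepsilon_0}$, and take $k$ large enough for the Filling Lemma.

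The metric $dr^2+i^{-2}\tanh^2(ir)\,g_S$, $0\leq r\leq i$, on $D^k$ has positive curvature and strictly convex boundary. Its product with $(E,g_{\varepsilon_0/i})$ is $E$-admissible, with $f=0$. Based over the center of $D^k$, these products converge to $Z\times[0,\infty)$. Apply the Filling Lemma and then Lemma \ref{Nest}.
\end{proof}

\section{Nullhomotopy radius and typical tangent cones}

In this section we prove Corollary \ref{Null} and Theorem \ref{Typical}.

\begin{proof}[Proof of Corollary \ref{Null}]
Let $M$ be the manifold constructed for Theorem \ref{Main}. The disc $W_i$ contains the region $\{r\leq L_i\}$ of $X$, where $L_i\to\infty$. Let $U_i\subset M$ be the compact region bounded by the hypersurface over $\{r=L_i\}$. It is homeomorphic to $\{r\leq L_i\}\times S^q\times S^q$, so $\pi_1(U_i)\cong\Gamma$. It contains $B_p(L_i\lambda_i/2)$ for large $i$.

Fix loops in $X\setminus\{x\}$ that generate $\Gamma$. They give loops based at $p$ that generate $\pi_1(U_i)$ and lie in $B_p(C\lambda_i)$, with $C$ independent of $i$. So $G(p,C\lambda_i,L_i\lambda_i/2)$ surjects onto $\Gamma$. Since $M$ is simply connected, $\rho(C\lambda_i)\geq L_i\lambda_i/2$ when $\Gamma$ is nontrivial.
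\end{proof}

For Theorem \ref{Typical} we use Wang's theorem \cite{Wa} in the following form. For each point $z$ of a Ricci limit space and each $\varepsilon>0$ there is $\delta>0$ such that all loops in $B_z(\delta)$ contract in $B_z(\varepsilon)$. By compactness, $\delta$ can be chosen uniformly on bounded sets. For a tangent cone at infinity $(Y,y)$ define
\[
\ell(Y)=\sup\{r:\text{every loop in }B_y(r)\text{ is contractible in }Y\}.
\]
Then $\ell(Y)>0$, and $\ell(Y)=\infty$ exactly when $Y$ is simply connected.

\begin{lemma}\label{Borel}
The function $\ell$ is Borel for the pointed Gromov-Hausdorff topology.
\end{lemma}
\begin{proof}
A \emph{chain} is a finite sequence of points that begins and ends at $y$. Call it \emph{$(\delta,R)$-null} if it can be reduced to a constant chain by inserting and deleting points of $B_y(R)$, with consecutive distances always less than $\delta$.

For $\delta'<\delta$ and $r<R$, consider the condition that every chain in $\overline{B_y(r)}$ with $n$ steps, each of length at most $\delta'$, is $(\delta,R)$-null. This is an open condition on $Y$. Indeed, such chains in a convergent sequence of spaces subconverge, and a reduction of the limit chain involves finitely many points and strict inequalities, so it can be copied in nearby spaces.

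Let $A_r$ be the set of $Y$ for which there is an integer $R>r$ such that, for each rational $\delta>0$, the condition holds for some rational $\delta'$ and all $n$. Then $A_r$ is Borel.

If $Y\in A_r$, choose $\delta$ so that loops of diameter at most $3\delta$ in $B_y(R+1)$ are contractible. Sample a loop in $B_y(r)$ finely and join consecutive points by geodesics. Neither this nor the moves in a reduction change its homotopy class. So $\ell(Y)\geq r$.

Conversely, let $r<r'<r''<\ell(Y)$. Using a fine finite net and Wang's theorem, every loop in $B_y(r')$ is homotopic in $B_y(r''+1)$ to a word in finitely many fixed loops in $B_y(r'')$. Choose $R>r''+1$ so that $B_y(R)$ contains nullhomotopies of these loops. A sufficiently fine chain in $\overline{B_y(r)}$ then spans a disc in $B_y(R)$, and a fine triangulation of the disc shows that the chain is $(\delta,R)$-null. So $Y\in A_r$.

Hence $\{\ell>r\}$ is the union of the sets $A_{r'}$ over rational $r'>r$.
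\end{proof}

\begin{proof}[Proof of Theorem \ref{Typical}]
Let $\mu$ be an invariant probability measure. Multiplying the metric of $Y$ by $e^t$ adds $t$ to $\log\ell(Y)$. So $\log\ell$ pushes the restriction of $\mu$ to $\{\ell<\infty\}$ forward to a finite translation invariant measure on $\R$. Such a measure is zero, and therefore $\ell=\infty$ almost everywhere.

By Gromov's compactness theorem, the tangent cones at infinity form a nonempty compact metrizable space, and rescaling is a continuous flow on it. An invariant probability measure exists by the Krylov-Bogolyubov theorem. So at least one tangent cone at infinity is simply connected.
\end{proof}

\noindent Keywords: Ricci curvature, tangent cone at infinity, fundamental group, nilmanifold, nullhomotopy radius

\noindent 2020 Mathematics Subject Classification: 53C20, 53C21, 53C23

\end{document}
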